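\documentclass[oneside,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{subsection}
\theoremstyle{definition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\newtheorem{construction}[equation]{Construction}
\newtheorem{recollection}[equation]{Recollection}
\newtheorem{remark}[equation]{Remark}
\newtheorem{warning}[equation]{Warning}
\newtheorem{question}[equation]{Question}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Spc}{\mathcal{S}\mathrm{pc}}
\newcommand{\Model}{\mathcal{M}\mathrm{odel}}
\newcommand{\pcat}{\mathcal{P}}
\newcommand{\gcat}{\mathcal{G}}
\newcommand{\qcat}{\mathcal{Q}}
\newcommand{\dcat}{\mathcal{D}}
\newcommand{\h}{\mathrm{h}}
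\newcommand{\rH}{\widetilde{H}}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title[Cogroups and rational cohomology rings]{Cogroups, suspensions, and the realization of rational cohomology rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Answering a question of Hopf, Quillen showed that a connected graded-commutative $\Q$-algebra of finite type is the cohomology ring of a space provided that it vanishes in degree one. By work of Hopkins and of Klein--Schw\"anzl--Vogt, a homotopy coherent cogroup is a suspension provided that it is $2$-connected. We settle the next case of both problems, in the negative.

We treat cogroups as functors out of a Malcev theory in the sense of Balderrama--Pstr\k{a}gowski. This attaches a cohomology ring to each cogroup, and we prove that every connected graded-commutative $\Q$-algebra of finite type arises from a simply connected cogroup.

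We then exhibit an algebra with Betti numbers $(1,6,6,2)$ which is not the rational cohomology ring of any space, finite or not. It follows that for each $n\geq 1$ there is an $n$-connected $\E_n$-cogroup which is not an $n$-fold suspension.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Realization theorems in homotopy theory usually build a space as the limit of a tower, and use simple connectivity to control the homology of that limit. It is often unclear whether this hypothesis belongs to the theorem or only to its proof. This paper decides the matter for two classical problems:
\begin{enumerate}
\item \emph{The Hopf--Steenrod problem over $\Q$.} Is every connected graded-commutative $\Q$-algebra $A$ of finite type the rational cohomology ring of a space? This is true if $A^1=0$ \cite{Quillen}.
\item \emph{The desuspension problem.} Is every simply connected $\E_1$-cogroup a suspension? This is true for $2$-connected cogroups \cite{Hopkins,KSV}.
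\end{enumerate}
To our knowledge both questions have remained open. We show that the answer to each is no.

We describe cogroups using the work of Balderrama and Pstr\k{a}gowski \cite{BP}. They view the models of a Malcev theory $\pcat$ as formal simplicial resolutions by objects of $\pcat$, and as a deformation whose special fibre is governed by the ordinary category $\h\pcat$. A functor on free objects can then be extended to all models by geometric realization. We combine their results with a tower of Sullivan realizations to construct a cogroup with any prescribed cohomology ring, so that a counterexample to (1) gives a counterexample to (2).

The counterexample to (1) comes from an elementary deformation argument, which does not rely on the results of \cite{BP}. We deform the cochains of a space along a one-parameter family of local systems. For a suitable algebra the special fibre forces certain classes to deform to all orders, and we show that this imposes a relation on cup products which the algebra does not satisfy.

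\subsection{Summary of results}

For $n\geq 1$, let $\gcat_n\subset\Spc_*$ be the full subcategory of wedges of $n$-spheres. It is a Malcev theory whose models are the $(n-1)$-connected pointed spaces, or equivalently the grouplike $\E_n$-spaces.

\begin{definition}[\ref{def:cogroup}]
An \emph{$\E_n$-cogroup} is a coproduct-preserving functor $f\colon\gcat_n\to\Spc_*$. Its \emph{underlying space} is $f(S^n)$. It is an \emph{$n$-fold suspension} if $f\simeq X\wedge(-)$ for a pointed space $X$.
\end{definition}

Such a functor extends to all models of $\gcat_n$. By evaluating the extension on $S^n\times S^n$, we obtain a product on $H^*(f)=\rH^{*+n}(f(S^n);\Q)$. For $f=X\wedge(-)$ this is the cup product of $X$. With cogroups in place of spaces, Quillen's theorem needs no hypothesis in degree one.

\begin{theorem}[\ref{thm:realize}]\label{intro:realize}
Let $A$ be a connected graded-commutative $\Q$-algebra of finite type and let $n\geq1$. There is an $\E_n$-cogroup $f$ with $H^*(f)\cong A^{>0}$ whose underlying space is an $n$-connected wedge of rational spheres.
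\end{theorem}

For spaces the situation is different. Fix a quadratic number field $K$, such as $\Q(\sqrt2)$, and consider the $\Q$-subalgebra
\[
A_K=\Q\oplus\Lambda^1_K(K^3)\oplus\Lambda^2_K(K^3)\oplus\Lambda^3_K(K^3)
\]
of the exterior algebra $\Lambda_K(K^3)$. It is obtained from the $K$-cohomology of the $3$-torus by shrinking the degree zero part to $\Q$, and it has Betti numbers $(1,6,6,2)$.

\begin{theorem}[\ref{thm:main}]\label{intro:main}
There is no space $X$ with $H^*(X;\Q)\cong A_K$. In fact, there is no space whose rational cohomology ring agrees with $A_K$ in degrees $\leq 3$.
\end{theorem}

No finiteness condition is placed on $X$ or on its fundamental group. The degree $3$ is the least possible (Remark~\ref{rmk:sharp}). The theorem also yields Poincar\'e duality algebras of every dimension $d\geq7$ which are not cohomology rings (Corollary~\ref{cor:pd}).

The obstruction is the following relation, valid in every space. A class $\varepsilon\in H^1(X;K)$ determines a local system with fibre $K[[z]]$ and monodromy $\exp(z\varepsilon)$. We say that a class in $H^*(X;K)$ \emph{survives along $\varepsilon$} if it lifts to this local system.

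\begin{theorem}[\ref{thm:vanishing}]
Let $X$ be a space, let $\varepsilon\in H^1(X;K)$, and let $\bar\varepsilon$ be its Galois conjugate. If $a,b\in H^*(X;K)$ survive along $\varepsilon$, then $\bar\varepsilon ab=0$.
\end{theorem}

Theorems~\ref{intro:realize} and~\ref{intro:main} together answer the desuspension problem and its iterated form.

\begin{theorem}[\ref{thm:cogroup}]
For every $n\geq1$, the $n$-connected space
\[
\bigvee_6S^{n+1}_\Q\vee\bigvee_6S^{n+2}_\Q\vee\bigvee_2S^{n+3}_\Q
\]
underlies an $\E_n$-cogroup which is not an $n$-fold suspension. For $n=1$, this cogroup is not equivalent to a suspension even as a co-$H$-space.
\end{theorem}

\subsection{A brief history of the two problems}

The problem of deciding which algebras are cohomology rings is discussed by Steenrod in \cite{Steenrod}. Over $\Q$ there are no cohomology operations to obstruct realization. Quillen \cite{Quillen}, who attributes the question to Hopf, solved the simply connected case. Sullivan's theory \cite{Sullivan77} extends this to algebras whose minimal model has finite type, and Sullivan also realized all Poincar\'e duality algebras of dimension three by closed manifolds \cite{Sullivan75}.

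When $A^1\neq0$, the minimal model of $A$ need not have finite type, and its spatial realization can have far too much cohomology. Ivanov and Mikhailov \cite{IM} proved that this happens already for a wedge of two circles. Their theorem shows that the standard construction fails, but it does not rule out other constructions. Their argument, like ours, exploits the gap between algebraic and completed tensor products of power series rings.

The closest earlier obstructions are due to Dimca--Papadima--Suciu \cite{DPS} and Dimca--Papadima \cite{DP}. They show that the resonance varieties of a formal space with finite skeleta are unions of rationally defined linear subspaces. The idea of using a subspace of irrational slope comes from their work. Their proofs need the finiteness hypothesis in order to know that the jump loci of local systems are algebraic varieties, and Theorem~\ref{thm:vanishing} is what allows us to do without it. Deforming cochains along $\exp(z\varepsilon)$ goes back to Novikov \cite{Novikov}. Products of surviving classes were used by Farber \cite{Farber} to estimate the number of zeros of a closed $1$-form.

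Turning to cogroups, Berstein and Harper \cite{BH} found cogroups in the homotopy category which are not suspensions. That full coherence suffices in the $2$-connected case is due to Hopkins \cite{Hopkins} and Klein--Schw\"anzl--Vogt \cite{KSV}; iterated suspensions of simply connected spaces are treated by Blomquist--Harper \cite{BlH}. The recognition principle of \cite{FMW} concerns strict coalgebras over the little cubes operad, which are more rigid than the objects considered here. The relation between cogroups in the rational homotopy category and graded coalgebras goes back to Berstein \cite{Berstein} and Scheerer \cite{Scheerer}, and our ring $H^*(f)$ is a version of their invariant.

\begin{question}
Our results leave the following open.
\begin{enumerate}
\item Which finite-dimensional graded-commutative $\Q$-algebras are cohomology rings? Is each realizable one the cohomology ring of a finite complex?
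\item Is there a simply connected $\E_1$-cogroup which is not a suspension and whose underlying space is a finite complex?
\end{enumerate}
\end{question}

\subsection{Conventions}

We write $\Spc_*$ for the $\infty$-category of pointed spaces and $\Spc_*^{\geq n}$ for its full subcategory of $(n-1)$-connected spaces, which is closed under colimits. Cohomology is singular cohomology. A nonnegatively graded $\Q$-algebra $A$ is \emph{connected} if $A^0=\Q$, and has \emph{finite type} if each $A^j$ is finite-dimensional. Tensor products are never completed.

\section{Cogroups as derived functors}\label{sec:cogroups}

In this section we place cogroups in the setting of Malcev theories. We collect what we need from \cite{BP} in \S\ref{ssec:spheres}, and use it in \S\ref{ssec:ring} to define the cohomology ring of a cogroup.

\subsection{Theories of spheres}\label{ssec:spheres}

A \emph{theory} is an $\infty$-category $\pcat$ with small coproducts which is generated by a set of objects under coproducts and retracts. Its \emph{models} are the presheaves of spaces taking coproducts to products. It is \emph{Malcev} if each object admits, in $(\h\pcat)^{\mathrm{op}}$, a ternary operation $t$ with $t(x,x,y)=y=t(y,x,x)$. This holds when each object is a cogroup in $\h\pcat$.

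\begin{recollection}\label{rec:bp}
We use the following results of Balderrama and Pstr\k{a}gowski.
\begin{enumerate}
\item For $n\geq1$ the theory $\gcat_n$ is Malcev, and the restricted Yoneda embedding is an equivalence $\Spc_*^{\geq n}\simeq\Model_{\gcat_n}$ \cite[Example 6.3.4]{BP}. Effective epimorphisms of models are detected levelwise \cite[Proposition 3.3.3]{BP}. In $\Spc_*^{\geq1}$ they are therefore the maps which are surjective on $\pi_1$.
\item Let $\pcat$ be a Malcev theory and $\dcat$ a cocomplete $\infty$-category. Restriction is an equivalence from the functors $\Model_\pcat\to\dcat$ preserving geometric realizations to all functors $\pcat\to\dcat$. The extension $f_!$ of a functor $f$, which we call its \emph{derived functor}, preserves all colimits if and only if $f$ preserves coproducts \cite[Theorem 4.2.3]{BP}.
\item For models of a Malcev theory, geometric realization commutes with arbitrary small products, and with pullbacks along levelwise effective epimorphisms \cite[Corollary 4.1.8]{BP}.
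\end{enumerate}
\end{recollection}

\begin{definition}\label{def:cogroup}
An \emph{$\E_n$-cogroup} is a coproduct-preserving functor $f\colon\gcat_n\to\Spc_*$, and its \emph{underlying space} is $f(S^n)$. We call $f$ an \emph{$n$-fold suspension} if it is equivalent to $X\wedge(-)$ for some pointed space $X$.
\end{definition}

\begin{remark}
This agrees with the operadic notion. By the Yoneda lemma, an $\E_n$-cogroup with underlying space $Y$ is the same as a lift of $\mathrm{map}_*(Y,-)$ to a functor valued in $\Model_{\gcat_n}$. By Recollection~\ref{rec:bp}(1) and the recognition principle for loop spaces \cite{May}, this is a lift to grouplike $\E_n$-spaces.
\end{remark}

\subsection{The cohomology ring of a cogroup}\label{ssec:ring}

Cup products in $X\wedge S^n$ vanish, but those of $X$ are still visible in $X\wedge(S^n\times S^n)$. This suggests evaluating a derived functor on a model which is not free.

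\begin{construction}\label{con:ring}
Let $f$ be an $\E_n$-cogroup with underlying space $Y$. As $f_!$ preserves colimits, $T=f_!(S^n\times S^n)$ is the mapping cone of a map $\Sigma^{n-1}Y\to Y\vee Y$, and there is a cofibre sequence
\[
Y\vee Y\longrightarrow T\xrightarrow{\ q\ }Y\wedge S^n.
\]
The two projections $T\to Y$ show that the first map is surjective on cohomology. Hence $q^*$ is injective.

Set $H^j(f)=\rH^{j+n}(Y;\Q)$. Given $u\in H^i(f)$ and $v\in H^j(f)$, choose $u_1,v_2\in\rH^*(T;\Q)$ restricting to $(u,0)$ and $(0,v)$ on $Y\vee Y$. Their product restricts to zero, so there is a unique $uv\in H^{i+j}(f)$ with
\[
u_1v_2=(-1)^{nj}q^*(uv\times\iota),
\]
where $\iota\in\rH^n(S^n;\Q)$ is the generator. As $T$ is a mapping cone, the image of $q^*$ annihilates $\rH^*(T;\Q)$. Thus $uv$ does not depend on the choices, and $H^*(f)$ acquires a bilinear product.
\end{construction}

\begin{lemma}\label{lem:ring}
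The product on $H^*(f)$ has the following properties.
\begin{enumerate}
\item A map $f\to g$ of $\E_n$-cogroups induces a multiplicative map $H^*(g)\to H^*(f)$.
\item There is a natural multiplicative isomorphism $H^*(X\wedge(-))\cong\rH^*(X;\Q)$.
\item If $n=1$, the product depends only on the co-$H$-space $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Recollection~\ref{rec:bp}(2), the map extends to a transformation $f_!\to g_!$, and so induces a map between the cofibre sequences.

(2) For $u=x\times\iota$ and $v=y\times\iota$, take $u_1=x\times\iota_1$ and $v_2=y\times\iota_2$, where $\iota_1,\iota_2$ are pulled back from the two factors. Then $u_1v_2=(-1)^{n|y|}xy\times\iota_1\iota_2$.

(3) In this case $T$ is the cone on the commutator of the two inclusions in the group $[Y,Y\vee Y]_*$, and the comultiplication of $Y$ determines this group.
\end{proof}

\section{Realization by cogroups}\label{sec:realize}

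We now prove that every algebra is realized by a cogroup. In \S\ref{ssec:towers} we show that a tower of connected spaces defines a derived functor, and give an algebraic criterion for computing it on free objects. In \S\ref{ssec:sullivan} we apply this to a tower obtained from a minimal model.

\subsection{Derived functors from towers}\label{ssec:towers}

Inverse limits do not usually commute with geometric realizations. The Malcev condition ensures that they do in the case we need.

\begin{lemma}\label{lem:derived}
Let $\{X_k\}_{k\geq0}$ be a tower of pointed connected spaces. Then
\[
F(W)=\lim_k\,(X_k\wedge W)
\]
defines a functor $\Spc_*^{\geq1}\to\Spc_*^{\geq1}$ which preserves geometric realizations.
\end{lemma}

\begin{proof}
Put $Z(W)=\prod_k(X_k\wedge W)$. This space is simply connected, and $Z$ preserves geometric realizations by Recollection~\ref{rec:bp}(3). The space $F(W)$ is the pullback of the diagonal $Z(W)\to Z(W)\times Z(W)$ along the graph of the shift map. This pullback is connected, so it is also a pullback in $\Spc_*^{\geq1}$. The diagonal is surjective on $\pi_1$, and hence is an effective epimorphism there. A second application of Recollection~\ref{rec:bp}(3) finishes the proof.
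\end{proof}

If the $X_k$ are rational and $W\in\gcat_1$, then the tower $\{X_k\wedge W\}$ lies in another Malcev theory, whose special fibre is easy to describe.

\begin{recollection}\label{rec:lie}
Let $\qcat\subset\Spc_*$ be the full subcategory of wedges of rational spheres of dimension at least $2$. It contains every simply connected rational suspension. For $Z\in\qcat$, the graded Lie algebra $\pi_*(\Omega Z)$ is free on generators of positive degree, and the Hurewicz map identifies its indecomposables with $\rH_{*+1}(Z)$; see \cite[\S24]{FHT}.
\end{recollection}

The following is a special case of the Whitehead theorem for pro-spaces \cite{AM}. For $\qcat$ it can be checked directly on Lie algebras.

\begin{lemma}\label{lem:pro}
Let $\{Z_k\}$ be a tower in $\qcat$, let $Z\in\qcat$, and let $Z\to\lim_kZ_k$ be a map. If $H_j(Z)\to\{H_j(Z_k)\}$ is a pro-isomorphism for each $j$, then the map is an equivalence.
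\end{lemma}

\begin{proof}
Filter the Lie algebras $\pi_*(\Omega Z)$ and $\pi_*(\Omega Z_k)$ by their lower central series. In degree $j$ the filtration has at most $j$ nonzero layers. As the Lie algebras are free, the $r$th layer is naturally the space of brackets of length $r$ and degree $j$ in the free Lie algebra on the indecomposables. This is a functor of the homology groups in degrees $\leq j+1$, so the map is a pro-isomorphism on each layer. By the five lemma it is a pro-isomorphism on each homotopy group. The claim now follows from the Milnor exact sequence.
\end{proof}

\subsection{The cogroup associated to an algebra}\label{ssec:sullivan}

Fix a connected graded-commutative $\Q$-algebra $A$ of finite type.

\begin{construction}\label{con:tower}
Give $A$ the zero differential and choose a minimal Sullivan model $(\Lambda V,d)\to A$ \cite[\S7]{BG}. The space $V=V^{\geq1}$ has a countable well-ordered basis in which the differential of each element involves only earlier ones. By transfinite induction, each basis element lies in a finite set of basis elements generating a differential subalgebra. Hence $\Lambda V$ is an increasing union of finitely generated minimal Sullivan algebras $\Lambda V_k$.

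Let $X_k$ be the spatial realization of $\Lambda V_k$. It is a pointed, connected, nilpotent rational space whose reduced homology groups are finite-dimensional over $\Q$, and $H^*(X_k;\Q)\cong H^*(\Lambda V_k)$ naturally \cite[\S8]{Sullivan77}, \cite[\S10]{BG}. We obtain a tower $\{X_k\}$ and an isomorphism of algebras
\[
\colim_kH^*(X_k;\Q)\cong A.
\]
\end{construction}

\begin{theorem}\label{thm:realize}
For each $n\geq1$ there is an $\E_n$-cogroup $f$ with $H^*(f)\cong A^{>0}$ multiplicatively, whose underlying space is an $n$-connected wedge of rational spheres.
\end{theorem}

\begin{proof}
Let $F$ be the functor which Lemma~\ref{lem:derived} associates to the tower of Construction~\ref{con:tower}. For $j\geq1$, write $A_j$ for the dual of $A^j$. All the vector spaces involved are finite-dimensional, so $H^j(X_k;\Q)\to A^j$ is surjective for large $k$, and its kernel dies at a later stage. Dually, $A_j\to\{H_j(X_k)\}$ is a pro-isomorphism.

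We first construct a map into $F(S^1)=\lim_k\Sigma X_k$. Each $\Sigma X_k$ lies in $\qcat$ and has finite-dimensional homotopy groups. Towers of finite-dimensional vector spaces have vanishing $\lim^1$. It follows that $F(S^1)$ is simply connected and rational, and that the Hurewicz maps give surjections
\[
\pi_{j+1}F(S^1)\cong\lim_k\pi_{j+1}(\Sigma X_k)\longrightarrow\lim_kH_j(X_k)\cong A_j.
\]
Lifting a basis of each $A_j$, we obtain a space $Y\in\qcat$ with $H_{j+1}(Y)=A_j$ and a map $Y\to F(S^1)$ inducing the above pro-isomorphisms on homology.

For any set $I$, the map $\bigvee_IY\to\{\bigvee_I\Sigma X_k\}$ is again a pro-isomorphism on each homology group. By Lemma~\ref{lem:pro}, the composite
\[
\bigvee_IY\longrightarrow\bigvee_IF(S^1)\longrightarrow F\Big(\bigvee_IS^1\Big)
\]
is an equivalence. Taking $I$ to be a point shows that $Y\simeq F(S^1)$. The general case then shows that $F$ preserves coproducts of objects of $\gcat_1$. By Lemma~\ref{lem:derived} and Recollection~\ref{rec:bp}(2), $F$ preserves all colimits.

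The restriction $f$ of $F$ to $\gcat_n$ is therefore an $\E_n$-cogroup, with underlying space $\Sigma^{n-1}Y$. By Lemma~\ref{lem:ring}(1,2), the projections $f\to X_k\wedge(-)$ induce a multiplicative map
\[
A^{>0}\cong\colim_k\rH^*(X_k;\Q)\longrightarrow H^*(f).
\]
In degree $j$ this map is dual to the identity of $A_j$, so it is an isomorphism.
\end{proof}

\section{Deformations of cohomology classes}\label{sec:deform}

This section shows that $A_K$ is not a cohomology ring. After fixing notation in \S\ref{ssec:local}, we prove in \S\ref{ssec:vanishing} that surviving classes satisfy an unexpected relation. In \S\ref{ssec:rigid} we show that the ring structure of $A_K$ forces enough classes to survive for this relation to give a contradiction.

Throughout, $K$ is a quadratic number field with conjugation $\lambda\mapsto\bar\lambda$, and $X$ is an arbitrary space. We write $(C,\delta_0)$ for the complex of $K$-valued singular cochains on $X$. As $K$ is finite over $\Q$, its cohomology is $H^*(X;\Q)\otimes_\Q K$.

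\subsection{Exponential local systems}\label{ssec:local}

Fix $\varepsilon\in H^1(X;K)$ and a cocycle $e\in C^1$ representing it. The conjugate cocycle $\bar e$ represents the conjugate class $\bar\varepsilon$.

\begin{recollection}\label{rec:twisted}
Let $M$ be a $K$-vector space with a linear action of the additive group of $K$, and write $t^\lambda$ for the action of $\lambda$. Then $e$ makes $M$ into a local system on $X$. Its cochain complex $C^*(X;M)$ consists of the $M$-valued functions on singular simplices, with differential
\[
(\delta u)(\sigma)=t^{e(\sigma_{01})}u(d_0\sigma)+\sum_{i\geq1}(-1)^iu(d_i\sigma).
\]
Here $\sigma_{ij}$ is the edge of $\sigma$ from vertex $i$ to vertex $j$. If $M'$ is another such vector space and $M\otimes_KM'$ has the diagonal action, there is a cup product
\[
C^p(X;M)\times C^q(X;M')\to C^{p+q}(X;M\otimes_KM'),
\]
\[
(u\cup v)(\sigma)=u(\sigma|_{[0,p]})\otimes t^{e(\sigma_{0p})}v(\sigma|_{[p,p+q]}),
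\]
and it satisfies the Leibniz rule.
\end{recollection}

\begin{definition}
Let $O$ denote $K[[z]]$ with $t^\lambda$ acting as multiplication by $\exp(\lambda z)$. A class in $H^*(X;K)$ \emph{survives along $\varepsilon$} if it lies in the image of the map $H^*(X;O)\to H^*(X;K)$ which sets $z=0$.
\end{definition}

\begin{remark}\label{rmk:linear}
Expanding the exponential identifies $C^*(X;O)$ with $C[[z]]$, equipped with a differential
\[
\delta=\delta_0+z\delta_1+z^2\delta_2+\cdots,\qquad\text{where }\delta_1u=e\cup u.
\]
Thus $C^*(X;O)$ is a deformation of $C$, and on cohomology its first-order term is determined by the cup product.
\end{remark}

\subsection{A vanishing theorem}\label{ssec:vanishing}

Remark~\ref{rmk:linear} shows that a surviving class is annihilated by $\varepsilon$. To obtain a relation involving $\bar\varepsilon$, we differentiate in a direction which is invisible to the $z$-adic topology.

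\begin{lemma}\label{lem:derivation}
The field $K((z))$ has a $K$-linear derivation $\partial$ such that
\[
\partial\exp(\lambda z)=\bar\lambda\exp(\lambda z)\qquad\text{for all }\lambda\in K.
\]
\end{lemma}

\begin{proof}
By the Vandermonde determinant, the series $\exp(\lambda z)$ are linearly independent over $K$. The formula therefore defines a linear endomorphism of the subring which they span, and it is a derivation because conjugation is additive. A derivation with values in $K((z))$ extends to the fraction field of this subring. In characteristic zero it then extends to any larger subfield of $K((z))$, and in particular to the whole field.
\end{proof}

\begin{theorem}\label{thm:vanishing}
If $a,b\in H^*(X;K)$ survive along $\varepsilon$, then $\bar\varepsilon ab=0$.
\end{theorem}

\begin{proof}
Let $O^-$ denote $K[[z]]$ with $t^\lambda$ acting by $\exp(-\lambda z)$. The substitution $z\mapsto-z$ is an equivariant isomorphism $O\cong O^-$ preserving constant terms, so $b$ lifts to $H^*(X;O^-)$. Put $M=O\otimes_KO^-$ and define linear maps $\eta,\ell\colon M\to K$ by
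\[
\eta(g\otimes h)=g(0)h(0),\qquad \ell(g\otimes h)=\mathrm{ct}\big((\partial g)h\big),
\]
where $\mathrm{ct}$ denotes the coefficient of $z^0$ in a Laurent series. By Lemma~\ref{lem:derivation},
\[
\partial\big(\exp(\lambda z)g\big)\exp(-\lambda z)h=(\partial g)h+\bar\lambda gh.
\]
Taking constant terms, we find that
\begin{equation}\label{eq:ell}
\ell(t^\lambda m)=\ell(m)+\bar\lambda\,\eta(m)\qquad\text{for all }m\in M\text{ and }\lambda\in K.
\end{equation}

The cup product of lifts of $a$ and $b$ is a cocycle $u\in C^*(X;M)$ for which $\eta\circ u$ represents $ab$. Apply $\ell$ to the equation $(\delta u)(\sigma)=0$. By \eqref{eq:ell}, the result is
\[
\delta_0(\ell\circ u)(\sigma)+\bar e(\sigma_{01})\,\eta(u(d_0\sigma))=0.
\]
Hence $\bar e\cup(\eta\circ u)=-\delta_0(\ell\circ u)$ is a coboundary.
\end{proof}

\begin{warning}
The functional $\ell$ is defined only on the algebraic tensor product, and it depends on entire power series. For this reason the proof needs a single space on which $a$ and $b$ lift to all orders. It does not apply to a tower as in Construction~\ref{con:tower}, where lifting to a higher order may require passing to a later stage.
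\end{warning}

\subsection{Rigidity of the special fibre}\label{ssec:rigid}

We use the following standard form of the homological perturbation lemma \cite{Gugenheim,Crainic}.

\begin{lemma}\label{lem:perturb}
Let $(B,d_0)$ be a cochain complex of $K$-vector spaces with cohomology $E$, and let $i_0\colon E\to B$ be a linear choice of representing cocycles. Let $d=d_0+zd_1+z^2d_2+\cdots$ be a differential on $B[[z]]$. Then there exist:
\begin{enumerate}
\item A differential $d'=zd'_1+z^2d'_2+\cdots$ on $E[[z]]$, where $d'_1$ is the map induced by $d_1$;
\item Chain maps $i=\sum_m z^mi_m\colon E[[z]]\to B[[z]]$ and $p=\sum_m z^mp_m\colon B[[z]]\to E[[z]]$, where $i_0$ is the given map and $p_0$ sends each $d_0$-cocycle to its class.
\end{enumerate}
\end{lemma}

\begin{proof}
Split $B$ as the sum of $i_0(E)$ and a contractible complex. This gives a projection $p_0$ and a homotopy $h$ with $i_0p_0=1+d_0h+hd_0$. Put $\theta=d-d_0$. As $\theta$ is divisible by $z$, the series $\Theta=\sum_{m\geq0}(\theta h)^m\theta$ converges. The perturbation lemma states that $d'=p_0\Theta i_0$ is a differential, and that $i=i_0+h\Theta i_0$ and $p=p_0+p_0\Theta h$ are chain maps.
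\end{proof}

We next describe $A_K$ after extension of scalars. We have $A_K^{>0}=\Lambda_\Q^{>0}(\Q^3)\otimes_\Q K$. Moreover $K\otimes_\Q K\cong K\times K$, and conjugation in the second tensor factor exchanges the two idempotents. Therefore
\begin{equation}\label{eq:split}
A_K\otimes_\Q K\cong K\oplus\Lambda^{>0}U\oplus\Lambda^{>0}U',\qquad U\cdot U'=0,
\end{equation}
where $U$ and $U'$ are $3$-dimensional $K$-vector spaces in degree one, and conjugation of coefficients exchanges them.

\begin{proposition}\label{prop:survive}
Suppose that the algebra $H^*(X;K)$ agrees with \eqref{eq:split} in degrees $\leq3$, and let $0\neq\varepsilon\in U'$. Then every element of $U$ survives along $\varepsilon$.
\end{proposition}

\begin{proof}
We first cut $C^*(X;O)$ down to a smaller complex. Write $E=H^*(X;K)$, and let $N$ be the cohomology of $E$ with respect to multiplication by $\varepsilon$. This multiplication is exact on $K\oplus\Lambda^{>0}U'=\Lambda U'$ and is zero on $\Lambda^{>0}U$. Hence $N^j=\Lambda^jU$ for $j=1,2,3$.

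By Remark~\ref{rmk:linear} and Lemma~\ref{lem:perturb}, we obtain a differential on $E[[z]]$ of the form $zd$, where $d$ reduces modulo $z$ to multiplication by $\varepsilon$. Since multiplication by $z$ is injective, $d$ is itself a differential. Apply Lemma~\ref{lem:perturb} again, now to $(E[[z]],d)$ with the representatives $\Lambda^jU\subset E^j$, and multiply the resulting differential by $z$. Composing the chain maps from the two applications gives a differential
\[
D=z^2D_2+z^3D_3+\cdots
\]
on $N[[z]]$, together with chain maps
\[
I=\sum_mz^mI_m\colon N[[z]]\to C^*(X;O),\qquad P=\sum_mz^mP_m\colon C^*(X;O)\to N[[z]].
\]
For $x\in\Lambda^{>0}U$, the cocycle $I_0x$ represents $x$, and $P_0$ sends every cocycle representing $x$ to $x$.

We claim that $D$ vanishes on $N^1\oplus N^2$. Suppose not, and let $r\geq2$ be minimal such that $D_r$ is nonzero on $N^1\oplus N^2$. Let $S$ denote $K[[z,w]]$, with $t^\lambda$ acting by $\exp(\lambda(z+w))$. Then $C^*(X;S)=C[[z,w]]$, and its differential is obtained from $\delta$ by substituting $z+w$ for $z$. The same substitution gives a chain map
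\[
P(z+w)\colon C^*(X;S)\longrightarrow\big(N[[z,w]],D(z+w)\big).
\]
The map $O\otimes_KO\to S$ sending $g\otimes h$ to $g(z)h(w)$ is equivariant. For $a,b\in U$, let $c\in C^2(X;S)$ be the image of $Ia\cup Ib$ under this map. We compare the two sides of
\[
P(z+w)\,\delta c=D(z+w)\,P(z+w)\,c
\]
modulo terms of total degree greater than $r$ in $z$ and $w$.

On the left, $\delta(Ia)=I(Da)\equiv z^rI_0D_ra$, and similarly for $b$. The Leibniz rule gives
\[
\delta c\equiv z^r\,(I_0D_ra)\cup(I_0b)-w^r\,(I_0a)\cup(I_0D_rb).
\]
On the right, $P(z+w)c$ has constant term $ab$. We conclude that
\[
z^r\,(D_ra)\,b-w^r\,a\,(D_rb)=(z+w)^r\,D_r(ab)
\]
as polynomials with coefficients in $\Lambda^3U$. Since $r\geq2$, the coefficient of $z^{r-1}w$ gives $rD_r(ab)=0$. Thus $D_r$ vanishes on $N^2=\Lambda^2U$. The coefficient of $z^r$ now gives $(D_ra)b=0$ for all $a,b\in U$. The pairing $\Lambda^2U\times U\to\Lambda^3U$ is perfect, so $D_r$ vanishes on $N^1$ as well. This contradicts the choice of $r$ and proves the claim.

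It follows that for each $a\in U$ the cochain $Ia\in C^1(X;O)$ is a cocycle, and its constant term represents $a$.
\end{proof}

\begin{theorem}\label{thm:main}
There is no space $X$ for which $H^*(X;\Q)/H^{>3}(X;\Q)\cong A_K$ as graded algebras.
\end{theorem}

\begin{proof}
Suppose that $X$ is such a space, so that $H^*(X;K)$ agrees with \eqref{eq:split} in degrees $\leq3$. Choose $0\neq\varepsilon\in U'$. Then $\bar\varepsilon$ is a nonzero element of $U$, and we may extend it to a basis $\bar\varepsilon,a,b$ of $U$. The product $\bar\varepsilon ab$ generates $\Lambda^3U$, and so is nonzero. But $a$ and $b$ survive along $\varepsilon$ by Proposition~\ref{prop:survive}, so $\bar\varepsilon ab=0$ by Theorem~\ref{thm:vanishing}.
\end{proof}

\section{Applications}

We discuss consequences for rational homotopy theory in \S\ref{ssec:algebras}, and return to the desuspension problem in \S\ref{ssec:desuspension}.

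\subsection{Nonrealizable algebras}\label{ssec:algebras}

\begin{corollary}\label{cor:pd}
The following hold.
\begin{enumerate}
\item There is a minimal Sullivan algebra over $\Q$ with finite-dimensional cohomology which is not the minimal model of any space.
\item For each $d\geq7$ there is a Poincar\'e duality $\Q$-algebra of dimension $d$ which is not the rational cohomology ring of any space.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) Take the minimal model of $A_K$ with the zero differential, and apply Theorem~\ref{thm:main}.

(2) Form the trivial square-zero extension of $A_K$ by its dual module, graded so that the dual of $A_K^j$ lies in degree $d-j$. This is a Poincar\'e duality algebra of dimension $d$. As $d-3\geq4$, it agrees with $A_K$ in degrees $\leq3$, so Theorem~\ref{thm:main} applies.
\end{proof}

\begin{remark}\label{rmk:sharp}
Every finite-dimensional connected graded-commutative $\Q$-algebra $A$ with $A^{>2}=0$ is realizable. Choose bases $x_i$ of $A^1$ and $y_l$ of $A^2$ for which the constants in $x_ix_j=\sum_lc_{ij}^ly_l$ are integers. The presentation complex with generators $g_i$ and relators $\prod_{i<j}[g_i,g_j]^{c^l_{ij}}$ then has rational cohomology ring $A$. The top degree of $A_K$ is therefore as small as possible.
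\end{remark}

\begin{remark}
By \eqref{eq:split}, $A_K\otimes_\Q K$ is the $K$-cohomology ring of the wedge of two $3$-tori. Taking $K=\Q(\sqrt2)$, we obtain two $\Q$-algebras which become isomorphic over $\mathbb{R}$, one of which is the cohomology ring of a finite complex while the other is not the cohomology ring of any space.
\end{remark}

\subsection{Cogroups which do not desuspend}\label{ssec:desuspension}

\begin{theorem}\label{thm:cogroup}
For each $n\geq1$ there is an $\E_n$-cogroup $f$ with underlying space
\[
\bigvee_6S^{n+1}_\Q\vee\bigvee_6S^{n+2}_\Q\vee\bigvee_2S^{n+3}_\Q
\]
which is not an $n$-fold suspension. For $n=1$, there is no pointed space $X$ with an equivalence of co-$H$-spaces $f(S^1)\simeq\Sigma X$.
\end{theorem}

\begin{proof}
Theorem~\ref{thm:realize} provides an $\E_n$-cogroup $f$ with $H^*(f)\cong A_K^{>0}$. Its underlying space is a wedge of rational spheres, and so is determined by the Betti numbers of $A_K$. If $f\simeq X\wedge(-)$, then Lemma~\ref{lem:ring}(1,2) gives a multiplicative isomorphism $\rH^*(X;\Q)\cong A_K^{>0}$. Hence $H^*(X;\Q)\cong A_K$, contradicting Theorem~\ref{thm:main}. When $n=1$, Lemma~\ref{lem:ring}(3) yields the same contradiction from an equivalence of co-$H$-spaces.
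\end{proof}

\begin{warning}
Theorem~\ref{thm:cogroup} is a statement about the cogroup structure. The underlying space is a wedge of rational spheres, and so it carries other cogroup structures which do desuspend.
\end{warning}

\end{document}
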